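\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\AD}{\mathsf{AD}}
\newcommand{\DCR}{\mathsf{DC}_{\mathbb R}}
\newcommand{\Sb}{\boldsymbol{\Sigma}}
\newcommand{\Pb}{\boldsymbol{\Pi}}
\newcommand{\Db}{\boldsymbol{\Delta}}
\newcommand{\cG}{\check\Gamma}
\newcommand{\cX}{\check\Xi}
\newcommand{\lew}{\leq_{\mathrm W}}
\newcommand{\rel}[1]{\mathrel{#1}}

\title{Reduction and the prewellordering property}
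\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove in \(\ZF+\DCR\) that \(\Pb^1_n\)-reduction is equivalent to
the prewellordering property for \(\Pb^1_n\), and also to the second
separation property for \(\Sb^1_n\). The lightface classes behave in
the same way. It follows that \(\Pb^1_n\)-reduction implies
\(\Sb^1_{n+1}\)-reduction, so reduction never holds at two adjacent
\(\Pi\)-levels of the projective hierarchy. This settles a problem
left open by Hoffelner.

Assuming \(\AD\) as well, we show that if a nonselfdual pointclass is
closed under a real quantifier, then either it or its dual has the
prewellordering property. Neither \(V=L(\R)\) nor \(\AD^+\) is
needed. The main step is that complements, projections and
wellordered unions generate all sets of reals from the open sets.
\end{abstract}

\section{Introduction}

The classical proofs of the reduction property go through norms. One
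assigns ordinals to the points of two sets and gives each point to
the set which it enters first. This is how reduction is obtained for
\(\Pb^1_1\) and \(\Sb^1_2\), for the higher \(\Sigma\)-classes in
\(L\), and for the classes \(\Pb^1_{2k+1}\) and \(\Sb^1_{2k+2}\) under
projective determinacy \cite{addisonmosch,martin,moschovakis}. A norm
appears to carry much more information than the reductions derived
from it. In particular, norms pass from \(\Pb^1_n\) to
\(\Sb^1_{n+1}\) by taking minima.

Hoffelner has produced reduction by other means. He forced
\(\Pi^1_3\)-reduction over \(L\) together with the failure of
\(\Pi^1_3\)-uniformization \cite{reduction}, and he forced
\(\Pi^1_n\)-uniformization over \(L\) for any single \(n\geq3\)
\cite{global}. This leads to the problem of which levels can be
combined. As noted in \cite{global}, uniformization cannot hold at
consecutive \(\Pi\)-levels, while no corresponding restriction was
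known for reduction.

\medskip
\noindent\textbf{Question.}
Can \(\Pi^1_n\)-reduction and \(\Pi^1_{n+1}\)-reduction hold together?

\medskip
The answer is negative, because reduction on the \(\Pi\)-side always
comes from a norm.

We recall the definitions. Let \(\Gamma\) be a class of sets of reals
and \(\cG\) the class of their complements. Then \(\Gamma\) has the
\emph{reduction property} if any \(P_0,P_1\in\Gamma\) have disjoint
subsets \(J_i\subseteq P_i\) in \(\Gamma\) with the same union. It
has the \emph{separation property} if any two disjoint sets in
\(\Gamma\) are separated by a set in \(\Gamma\cap\cG\). The class
\(\cG\) has the \emph{second separation property} if, for
\(Y_0,Y_1\in\cG\), the differences \(Y_0\setminus Y_1\) and
\(Y_1\setminus Y_0\) have disjoint supersets in \(\Gamma\).
A \emph{norm} on \(A\) is a map \(\varphi:A\to\mathrm{Ord}\). Setting
\(\varphi(y)=\infty\) for \(y\notin A\), put
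\[
 x\leq^*_\varphi y\ \longleftrightarrow\
   x\in A\land\varphi(x)\leq\varphi(y),\qquad
 x<^*_\varphi y\ \longleftrightarrow\
   x\in A\land\varphi(x)<\varphi(y).
\]
If both relations are in \(\Gamma\), then \(\varphi\) is a
\emph{\(\Gamma\)-norm}. We say that \(\Gamma\) is \emph{normed}, or
has the \emph{prewellordering property}, if each of its sets carries
a \(\Gamma\)-norm.

\begin{theorem}\label{thm:main}
Work in \(\ZF+\DCR\) and let \(n\geq1\). The following are
equivalent:
\begin{enumerate}
\item \(\Sb^1_n\) has the second separation property,
\item \(\Pb^1_n\) has the reduction property,
\item \(\Pb^1_n\) has the prewellordering property.
\end{enumerate}
If they hold, then \(\Sb^1_{n+1}\) has the prewellordering and
reduction properties, and both \(\Sb^1_{n+1}\)-separation and
\(\Pb^1_{n+1}\)-reduction fail. The same assertions hold for the
lightface classes and for their relativizations to any real.
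\end{theorem}

Known models limit the possible improvements. In (1), ordinary
separation does not suffice, since \(\Sb^1_3\)-separation is
consistent with the failure of \(\Pb^1_3\)-reduction \cite{sepred}.
In (3), norms cannot be replaced by scales, since uniformization
fails in the model of \cite{reduction}. By the theorem, that model
separates the prewellordering property for \(\Pi^1_3\) from
uniformization. Finally, projective determinacy gives reduction at
\(\Pi\)-levels which are two apart.

The passage from reduction to norms is also an old problem in
determinacy theory. By a \emph{pointclass} we mean a class which
contains the clopen sets and is closed under continuous preimages.
Steel proved from \(\AD+\mathsf{DC}\) that if a pointclass is closed
under countable unions and intersections, then it or its dual has the
reduction property. Kechris \cite{kechris} asked whether the
prewellordering property satisfies such a dichotomy too, possibly
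under further closure assumptions. Kechris, Solovay and Steel
\cite{kss} treated the nonselfdual \(\Gamma\) which are in addition
closed under a real quantifier. They showed that the dichotomy holds
for \(\Gamma\) exactly when \(\Gamma\cap\cG\) is not closed under
wellordered unions, and they verified this condition in \(L(\R)\).
See \cite{steelclosure} and \cite[Section~2]{jackson} for the
resulting theory of projective-like hierarchies.

The required wellordered unions are available whenever all sets of
reals have \(\infty\)-Borel codes, and hence under \(\AD^+\). Whether
\(\AD\) provides such codes is open \cite{larson}. We obtain the
unions without them. To our knowledge this had not been done from
\(\AD+\DCR\) alone.

\begin{theorem}\label{thm:ad}
Work in \(\ZF+\DCR+\AD\).
\begin{enumerate}
\item If a nonselfdual pointclass \(\Gamma\) is closed under
\(\exists^\R\) or under \(\forall^\R\), then exactly one of
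\(\Gamma\) and \(\cG\) has the prewellordering property.
\item The only pointclass closed under complements, \(\exists^\R\)
and wellordered unions is \(\mathcal P(\R)\).
\end{enumerate}
\end{theorem}

\paragraph{Relation with earlier work.}
Our starting point is the proof in \cite[Section~2]{piside} that, for
\(k\geq2\), a \(\Db^1_k\) wellorder of the reals refutes
\(\Pb^1_k\)-reduction. There the two sets which reduce a universal
pair are read as a partial assignment of truth values, which is
\(\Db^1_k\) along any family on which it is total. This replaces the
norm in the usual proof of the restricted quantification theorem, and
it needs only second separation
\cite[Lemma~2.2 and Remark~2.3]{piside}. We use such partial
assignments to compare two reals, and we recover the norm itself from
the comparisons.

Several other ingredients are familiar. The comparison relation is an
analogue of the selector of a semirecursive set \cite{jockusch}.
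Lemma~\ref{lem:reflection} combines the proof of boundedness by the
recursion theorem with an \(\omega\)-step closure like those in the
reflection arguments of \cite{hms}. Lemma~\ref{lem:wadge} is Wadge's
game for pairs of sets. Such games were combined with the method of
Martin and Monk in Steel's proof of the separation theorem
\cite{steelsep}, and Lemma~\ref{lem:mm} is a variant of that method.

\paragraph{The constructions.}
For Theorem~\ref{thm:main}, second separation gives a total
\(\Sb^1_n\) relation under which a complete \(\Pb^1_n\) set \(U\) is
closed downward. We enlarge this relation twice. First, every
sequence in \(U\) determines a self-referential real which lies above
one of its terms. We place that real below all the terms, and the
transitive closure then prewellorders \(U\). Second, we merge levels
of this prewellordering until its initial segments become uniformly
\(\Pb^1_n\).

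For Theorem~\ref{thm:ad}, the relevant classes need not be closed
under finite unions, and transitive closures are too complicated. We
instead assign to \(y\) the Wadge rank of a set which records its
comparisons with all reals. The difficulty is to find a comparison
that is simple in each argument separately. It is supplied by a
Martin--Monk diagram in which each row is valid with probability at
least one half.

\paragraph{Organization.}
Section~\ref{sec:reduction} proves Theorem~\ref{thm:main}. The rest
of the paper assumes determinacy and does not depend on that section.
Section~\ref{sec:tame} constructs the comparison, and
Section~\ref{sec:limit} turns it into a norm at the limit levels.
Section~\ref{sec:verification} deduces Theorem~\ref{thm:ad}.

We take \(\R=\omega^\omega\) with its usual metric. Finite powers of
\(\R\) are identified with \(\R\) by a recursive pairing of digits,
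written \(\langle x,y\rangle\), and \((z)_m\) is the \(m\)-th term of
the sequence of reals coded by \(z\).

\section{From reduction to norms}\label{sec:reduction}

Let \(\Gamma\) be a class of relations on integers and reals. A real
\(e\) is a \emph{constant} for \(\Gamma\) if \(\Gamma\) is closed
under substituting \(e\) for a variable. Call \(\Gamma\)
\emph{suitable} if
\begin{itemize}
\item it contains the recursive relations and is closed under
recursive substitutions, \(\land\), \(\lor\), \(\exists^\omega\) and
\(\forall^\R\), and
\item there is \(G\subseteq\R^2\) in \(\Gamma\) such that each
\(P\subseteq\R\) in \(\Gamma\) is the section \(G_e\) at some
constant \(e\).
\end{itemize}
The classes \(\Pb^1_n\) and \(\Pi^1_n(a)\) are suitable. For the
latter, recursive reals \(e\) suffice.

\begin{theorem}\label{thm:general}
Work in \(\ZF+\DCR\). If \(\Gamma\) is suitable and \(\cG\) has the
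second separation property, then \(\Gamma\) is normed.
\end{theorem}

Fix such a \(\Gamma\) and put
\(U=\{\langle e,w\rangle:G(e,\langle e,w\rangle)\}\). Then
\(U\in\Gamma\), and for each \(P\subseteq\R\) in \(\Gamma\) there is a
constant \(e\) with
\begin{equation}\label{eq:fixed}
 \langle e,w\rangle\in U\ \longleftrightarrow\
 \langle e,w\rangle\in P\qquad(w\in\R).
\end{equation}
Given \(A\in\Gamma\), apply this to
\(P=\{\langle e,w\rangle:e\in\R,\ w\in A\}\). We see that \(A\) is the
preimage of \(U\) under \(w\mapsto\langle e,w\rangle\) for some
constant \(e\). So it is enough to find a \(\Gamma\)-norm on \(U\).

Call a binary relation \(S\) on \(\R\) \emph{safe} if \(x\rel Sy\) and
\(y\in U\) imply \(x\in U\). Unions and transitive closures of safe
relations are safe. The transitive closure of a relation in \(\cG\) is
in \(\cG\), uniformly in any further arguments, since a finite path
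is coded by a real.

\begin{lemma}\label{lem:total}
There is a safe relation \(R\in\cG\) such that for all reals \(x,y\)
we have \(x\rel Ry\) or \(y\rel Rx\).
\end{lemma}

\begin{proof}
Apply second separation to the complements of \(U\times\R\) and
\(\R\times U\). This gives disjoint \(J_0,J_1\in\Gamma\) with
\[
 U\times(\R\setminus U)\subseteq J_0,\qquad
 (\R\setminus U)\times U\subseteq J_1 .
\]
Put
\(x\rel Ry\longleftrightarrow\neg J_1(x,y)\lor\neg J_0(y,x)\).
If \(y\in U\) and \(x\notin U\), both disjuncts fail, so \(R\) is
safe. For arbitrary \(x,y\), either \(J_1(x,y)\) fails and
\(x\rel Ry\), or \(J_0(x,y)\) fails and \(y\rel Rx\).
\end{proof}

\begin{lemma}\label{lem:least}
There is a safe transitive relation \(S\supseteq R\) in \(\cG\) such
that every sequence \(\langle z_k:k<\omega\rangle\) in \(U\) has a
term \(z_m\) with \(z_m\rel Sz_k\) for all \(k\).
\end{lemma}

\begin{proof}
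By \eqref{eq:fixed}, choose a constant \(d\) such that for all \(z\),
\begin{equation}\label{eq:least}
 \langle d,z\rangle\in U\ \longleftrightarrow\
 (\exists m)\,\neg\bigl(\langle d,z\rangle\rel R(z)_m\bigr).
\end{equation}
Suppose that \((z)_k\in U\) for some \(k\). If
\(\langle d,z\rangle\notin U\), then \eqref{eq:least} gives
\(\langle d,z\rangle\rel R(z)_k\), contrary to the safety of \(R\).
Hence \(\langle d,z\rangle\in U\). This shows that the relation
\[
 R'=\{(\langle d,z\rangle,(z)_k):z\in\R,\ k<\omega\}
\]
is safe. Let \(S\) be the transitive closure of \(R\cup R'\).

If \(z\) codes a sequence in \(U\), then \(\langle d,z\rangle\in U\).
By \eqref{eq:least} and Lemma~\ref{lem:total}, there is \(m\) with
\((z)_m\rel R\langle d,z\rangle\). Since
\(\langle d,z\rangle\rel{R'}(z)_k\), we get \((z)_m\rel S(z)_k\) for
every \(k\).
\end{proof}

\begin{lemma}\label{lem:reflection}
There are a safe transitive relation \({\preceq}\supseteq S\) in
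\(\cG\) and a relation \(E\in\Gamma\) such that for all \(y\in U\) and
all \(x\),
\[
 x\preceq y\ \longleftrightarrow\ E(x,y).
\]
\end{lemma}

\begin{proof}
Write \(b^e_k(y)=\langle e,k{}^\frown y\rangle\). Each real has this
form for a unique triple \((e,k,y)\), which can be computed from it.
Let \(S^e_k\) be the transitive closure of
\[
 S\cup\{(b^e_j(y),y):j<k,\ y\in\R\}.
\]
The relation \(x\rel{S^e_k}y\) is in \(\cG\) in all four arguments.
By \eqref{eq:fixed} there is a constant \(e\) such that for all \(k\)
and \(y\),
\begin{equation}\label{eq:bound}
 b^e_k(y)\in U\ \longleftrightarrow\
 \neg\bigl(b^e_k(y)\rel{S^e_k}y\bigr).
\end{equation}
Fix this \(e\) and omit it from the notation.

We show by induction that each \(S_k\) is safe. This holds for
\(S_0=S\). Suppose \(S_k\) is safe and \(y\in U\). If
\(b_k(y)\notin U\), then \eqref{eq:bound} gives
\(b_k(y)\rel{S_k}y\), which contradicts safety. So \(b_k(y)\in U\),
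and therefore \(S_{k+1}\) is safe. By \eqref{eq:bound}, the induction
also yields
\begin{equation}\label{eq:strict}
 \neg\bigl(b_k(y)\rel{S_k}y\bigr)\qquad(y\in U,\ k<\omega).
\end{equation}

Let \(\preceq\) be the increasing union of the \(S_k\). It is safe,
transitive and in \(\cG\). Put
\[
 E(x,y)\ \longleftrightarrow\
 (\exists k)\,\neg\bigl(b_k(y)\rel Rx\bigr),
\]
and let \(y\in U\). If \(x\rel{S_k}y\), then \(b_k(y)\rel Rx\) is
excluded by \eqref{eq:strict} and transitivity, so \(E(x,y)\) holds.
Conversely, if \(b_k(y)\rel Rx\) fails, then \(x\rel Rb_k(y)\), and
so \(x\rel{S_{k+1}}y\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
The relation \(\preceq\) is transitive and contains \(R\), so it is a
total preorder. It contains \(S\), so by Lemma~\ref{lem:least} it has
no strictly descending sequence in \(U\). By \(\DCR\) it prewellorders
\(U\). Let \(\varphi\) be its rank function on \(U\). Safety gives the
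first of the following equivalences, and Lemma~\ref{lem:reflection}
gives the second:
\begin{align*}
 x<^*_\varphi y&\ \longleftrightarrow\ x\in U\land\neg(y\preceq x),\\
 x\leq^*_\varphi y&\ \longleftrightarrow\
   x<^*_\varphi y\lor\bigl(x\in U\land y\in U\land E(x,y)\bigr).
\end{align*}
Both right sides are in \(\Gamma\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let \(\Gamma\) be \(\Pb^1_n\) or \(\Pi^1_n(a)\). Given
\(P_0,P_1\in\Gamma\) and a \(\Gamma\)-norm on
\(\{i{}^\frown x:i<2,\ x\in P_i\}\), the sets
\begin{equation}\label{eq:reduce}
 \{x:0{}^\frown x\leq^*1{}^\frown x\},\qquad
 \{x:1{}^\frown x<^*0{}^\frown x\}
\end{equation}
reduce \(P_0,P_1\). Thus (3) implies (2). A reduction of the
complements of \(Y_0,Y_1\) witnesses second separation for
\(Y_0,Y_1\), so (2) implies (1). Theorem~\ref{thm:general} shows that
(1) implies (3).

The remaining steps are classical \cite[Section~4B]{moschovakis}. Let
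\(A\) be the projection of \(B\in\Gamma\), let \(\varphi\) be a
\(\Gamma\)-norm on \(B\), and put \(\psi(x)=\min_u\varphi(x,u)\). Then
\begin{equation}\label{eq:min}
 x\leq^*_\psi y\ \longleftrightarrow\
 (\exists u)(\forall w)\ (x,u)\leq^*_\varphi(y,w),
\end{equation}
and likewise for \(<^*\). Hence \(\exists^\R\Gamma\) is normed and has
the reduction property. It therefore lacks the separation property
\cite[Exercise~4B.12]{moschovakis}. Reduction for its dual would give
it the separation property, so this fails too.
\end{proof}

\begin{remark}
Closure of \(\Gamma\) under \(\forall^\R\) is needed for the
transitive closures. The proof does not decide whether, in \(\ZFC\),
\(\Sb^1_n\)-reduction implies that \(\Sb^1_n\) is normed.
\end{remark}

\section{Partial evaluations under determinacy}\label{sec:tame}

From now on we work in \(\ZF+\DCR+\AD\). In this section \(\Lambda\)
is a pointclass closed under complements and finite unions. A map
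from \(\R\) to a finite set is \emph{\(\Lambda\)-measurable} if its
fibres are in \(\Lambda\).

\begin{definition}
Let \(D\subseteq\R\) and let \(F\) be finite. A map \(w:D\to F\) is
\emph{tame} if \(w\circ f\) is \(\Lambda\)-measurable for every
continuous \(f:\R\to D\). It is \emph{extendible} if it is the
restriction of a \(\Lambda\)-measurable map on \(\R\).
\end{definition}

If \(w:D\to F\) is tame and \(g:\R\to\R\) is continuous, then
\(w\circ g\) is tame on every subset of \(g^{-1}[D]\). A total map is
tame exactly when it is \(\Lambda\)-measurable.

A strategy for either player in a game on \(\omega\) defines a
continuous map from the opponent's play to the player's own. For
player~I this map is a \emph{contraction}, meaning that it multiplies
distances by at most \(1/2\). Sums of bits are taken modulo~\(2\).

\begin{lemma}\label{lem:wadge}
Suppose \(w:D\to2\) is tame and \(v:C\to2\) is not extendible. Then
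there is a contraction \(g:\R\to\R\) with \(g[D]\subseteq C\) and
\(v(g(x))=w(x)\) for \(x\in D\).
\end{lemma}

\begin{proof}
Player~I plays \(z\) and player~II plays \(x\). Player~I wins if
\(x\notin D\), or if \(x\in D\), \(z\in C\) and \(v(z)=w(x)\). A
winning strategy \(\tau\) for~II would map \(\R\) into \(D\), and
\(1+w\circ\tau\) would be a \(\Lambda\)-measurable extension of \(v\).
So I has a winning strategy, which is the required \(g\).
\end{proof}

For the rest of the section, fix a map \(v:C\to2\) which is tame and
not extendible.

\begin{lemma}\label{lem:selection}
Let \(1\leq k<\omega\), and let \(M(x)\subseteq2^k\) be given for
\(x\in D\). Suppose that for every contraction \(\sigma:\R\to D\)
there is a \(\Lambda\)-measurable \(r:\R\to2^k\) with
\(r(a)\in M(\sigma(a))\) for all \(a\). Then there are continuous maps
\(\tau_j:\R\to\R\), \(j<k\), such that \(\tau_j[D]\subseteq C\) and
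\[
 \langle v(\tau_j(x)):j<k\rangle\in M(x)\qquad(x\in D).
\]
\end{lemma}

\begin{proof}
Player~I plays \(x\) and player~II plays
\(z=\langle z_j:j<k\rangle\). Player~II wins if \(x\notin D\), or if
\(x\in D\), all \(z_j\) are in \(C\) and
\(\langle v(z_j):j<k\rangle\in M(x)\). A winning strategy for~II gives
the maps \(\tau_j\).

Suppose \(\sigma\) is winning for~I. Its range is contained in \(D\),
so the hypothesis provides \(r=\langle r_j:j<k\rangle\). By
Lemma~\ref{lem:wadge} there are contractions \(g_j:\R\to C\) with
\(v\circ g_j=r_j\). The contraction
\(z\mapsto\langle g_j(z):j<k\rangle\) has a fixed point \(z\). All its
coordinates are in \(C\), and
\(\langle v(z_j):j<k\rangle=r(z)\in M(\sigma(z))\). So \(z\) defeats
\(\sigma\).
\end{proof}

\begin{lemma}\label{lem:mm}
Let \(\sigma_0,\sigma_1\) be contractions with
\(\sigma_0^{-1}[C]\cup\sigma_1^{-1}[C]=\R\). For \(\varepsilon<2\) put
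\[
 D_\varepsilon=\{a:\sigma_0(a),\sigma_1(a)\in C\ \land\
       v(\sigma_1(a))=v(\sigma_0(a))+\varepsilon\}.
\]
Then the restriction of \(v\circ\sigma_0\) to \(D_\varepsilon\) is
extendible.
\end{lemma}

\begin{proof}
Suppose not. For \(s<2\) the map \(v+s\) is tame, so
Lemma~\ref{lem:wadge} gives a contraction \(h_s\) with
\(h_s[C]\subseteq D_\varepsilon\) and
\(v(\sigma_0(h_s(z)))=v(z)+s\) for \(z\in C\). For \(s,p<2\) put
\(g_{s,p}=\sigma_p\circ h_s\). These contractions have two properties.
\begin{itemize}
\item[(i)] For all \(s\) and \(z\), at least one of \(g_{s,0}(z)\) and
\(g_{s,1}(z)\) is in \(C\).
\item[(ii)] If \(z\in C\), then \(g_{s,p}(z)\in C\) and
\(v(g_{s,p}(z))=v(z)+s+\varepsilon p\).
\end{itemize}

Let \(\mu\) be the uniform product measure on \((2\times2)^\omega\).
By \(\AD\), every subset of this space is measurable. For a point
\(q=\langle(s_n,p_n):n<\omega\rangle\) there is a unique sequence of
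reals with
\[
 z_n(q)=g_{s_n,p_n}(z_{n+1}(q))\qquad(n<\omega),
\]
because the maps are contractions. The real \(z_n(q)\) depends only on
the coordinates of \(q\) from \(n\) on. Put
\[
 V_n=\{q:z_n(q)\in C\},\qquad V=\bigcap_{n<\omega}V_n .
\]
Changing \(p_n\) preserves \(\mu\) and does not affect \(z_{n+1}\).
By~(i) it maps the complement of \(V_n\) into \(V_n\), so
\(\mu(V_n)\geq1/2\). By~(ii) the sets \(V_n\) decrease. Hence
\(\mu(V)\geq1/2\).

Let \(\rho_n\) be the involution which changes \(s_n\). It preserves
\(\mu\), and it preserves \(V=\bigcap_{m>n}V_m\). For \(q\in V\),
(ii) gives
\[
 v(z_0(q))=v(z_{n+1}(q))+\sum_{m\leq n}(s_m+\varepsilon p_m).
\]
Thus the set \(X=\{q\in V:v(z_0(q))=1\}\) satisfies
\(X\mathbin\triangle\rho_n[X]=V\) for every \(n\). Choose a clopen
\(X'\) with \(\mu(X\mathbin\triangle X')<1/4\). For large \(n\) we
have \(\rho_n[X']=X'\), and so
\(\mu(X\mathbin\triangle\rho_n[X])<1/2\). This is a contradiction.
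\end{proof}

The next proposition evaluates one of two arguments. The point is
that the evaluation stays tame when just one argument is known to be
in \(C\).

\begin{proposition}\label{prop:parallel}
Let \(D=(C\times\R)\cup(\R\times C)\). There are continuous maps
\(\tau_0,\tau_1:\R^2\to\R\) sending \(D\) into \(C\) such that the
tame map \(t=(v\circ\tau_0,v\circ\tau_1):D\to2\times2\) satisfies
\[
 t(x,y)\in\{(0,v(x)),(1,v(y))\}\qquad(x,y\in C).
\]
\end{proposition}

\begin{proof}
Let \(M(x,y)\) be the displayed set if \(x,y\in C\), and
\(2\times2\) at the other points of \(D\). We verify the hypothesis of
Lemma~\ref{lem:selection}. Let
\(\sigma=(\sigma_0,\sigma_1):\R\to D\) be a contraction. For
\(\varepsilon<2\), Lemma~\ref{lem:mm} gives a \(\Lambda\)-measurable
\(u_\varepsilon:\R\to2\) which agrees with \(v\circ\sigma_0\) on
\(D_\varepsilon\). Put
\[
 r(a)=(u_0(a)+u_1(a),\,u_0(a)).
\]
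Only the points of \(D_0\cup D_1\) need to be checked. For
\(a\in D_0\), both \(v(\sigma_0(a))\) and \(v(\sigma_1(a))\) equal
\(u_0(a)\). For \(a\in D_1\) we have \(v(\sigma_i(a))=u_1(a)+i\),
which equals \(u_0(a)\) when \(i=u_0(a)+u_1(a)\). In both cases
\(r(a)\in M(\sigma(a))\).
\end{proof}

\section{Norms at the limit levels}\label{sec:limit}

\subsection{Wadge classes}

We write \(A\lew B\) if \(A\) is a continuous preimage of \(B\). The
\emph{join} of sets \(A_n\) is \(\{n{}^\frown x:x\in A_n\}\). We use
the following standard consequences of \(\AD+\DCR\). For the first
three see \cite{vanwesepwadge} or \cite[Section~2]{jackson}.
\begin{itemize}
\item[(W1)] Each \(A\subseteq\R\) has an ordinal \emph{Wadge rank}
\(|A|\). The ranks form an initial segment of the ordinals, and
\(|A|\leq|B|\) exactly when \(A\lew B\) or \(\R\setminus A\lew B\).
If \(|A|<|B|\), then both reductions exist.
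\item[(W2)] If \(A\lew\R\setminus A\), then \(A\) is Wadge reducible
to a countable join of sets of smaller rank.
\item[(W3)] Let \(\Gamma\) be a nonselfdual pointclass. Every set in
\(\Gamma\) is Wadge reducible to every set outside \(\cG\). The class
\(\Gamma\) is closed under countable joins and has a universal set.
\item[(W4)] For nonselfdual \(\Gamma\), exactly one of \(\Gamma\) and
\(\cG\) has the separation property \cite{steelsep,vanwesep}.
\end{itemize}
Conversely to (W3), a pointclass with a universal set is nonselfdual
by diagonalization. Closure under joins shows that a nonselfdual
pointclass closed under \(\exists^\R\) is closed under countable
unions. Dually, closure under \(\forall^\R\) gives closure under
countable intersections.

\begin{theorem}\label{thm:limit}
Let \(\Lambda\neq\mathcal P(\R)\) be a pointclass closed under
complements, countable unions and \(\exists^\R\). Then
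\(\Lambda=\Gamma\cap\cG\) for a nonselfdual normed pointclass
\(\Gamma\) closed under \(\forall^\R\). Every set in \(\Gamma\) is a
wellordered union of sets in \(\Lambda\).
\end{theorem}

Fix such a \(\Lambda\). It contains every set that is projective in
finitely many of its members. Continuous maps have real codes, the
set of codes is projective, and so is evaluation. Hence Wadge
reducibility between sections of relations in \(\Lambda\) is again a
relation in \(\Lambda\). The ranks of the sets in \(\Lambda\) have no
maximum. To see this, let \(B\in\Lambda\) and let \(B'\) be the join
of \(B\) and its complement. The set of codes \(c\) of continuous maps
\(f_c\) with \(f_c(c)\notin B'\) lies in \(\Lambda\) and is not
reducible to \(B'\), so its rank exceeds \(|B|\).

Let \(G\) have the least rank \(\lambda\) among the sets outside
\(\Lambda\). Then \(\Lambda=\{A:|A|<\lambda\}\). By (W2), the class
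\(\Gamma=\{A:A\lew G\}\) is nonselfdual, and
\(\Gamma\cap\cG=\Lambda\). By (W4), after replacing \(G\) by its
complement if necessary, \(\cG\) has the separation property and
\(\Gamma\) does not. Tameness and extendibility refer to \(\Lambda\).
The first part of the next lemma is due to Steel \cite{steelclosure}.

\begin{lemma}\label{lem:steel}\leavevmode
\begin{enumerate}
\item \(\Gamma\) is closed under \(\forall^\R\), and hence under
countable intersections.
\item Some tame map into \(2\) is not extendible.
\item If \(D\in\Gamma\) and \(w:D\to2\) is tame, then
\(w^{-1}(1)\in\Gamma\).
\end{enumerate}
\end{lemma}

\begin{proof}
Fix disjoint \(A_0,A_1\in\Gamma\) which no set in \(\Lambda\)
separates.

(1) Otherwise \(\exists^\R\cG\not\subseteq\cG\), and (W3) gives
\(\Gamma\subseteq\exists^\R\cG\). Write \(A_i\) as the projection of
\(B_i\in\cG\). The sets \(\{(x,y_0,y_1):B_i(x,y_i)\}\), \(i<2\), are
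disjoint and in \(\cG\). Let \(X\in\Lambda\) contain the first and
avoid the second. Then
\(\{x:(\exists y_0)(\forall y_1)\,X(x,y_0,y_1)\}\) is in \(\Lambda\)
and separates \(A_0\) from \(A_1\), a contradiction.

(2) Give the value \(i\) to the points of \(A_i\). This map is not
extendible. It is tame because the preimages of \(A_0\) and \(A_1\)
under a continuous map into \(A_0\cup A_1\) are complementary sets in
\(\Gamma\).

(3) The characteristic function of \(G\) is not extendible. By
Lemma~\ref{lem:wadge}, \(w^{-1}(1)=D\cap g^{-1}[G]\) for a continuous
\(g\). Now use (1).
\end{proof}

\subsection{The norm}

\begin{lemma}\label{lem:family}
There are sets \(P\subseteq Z\) in \(\Gamma\), with
\(P\notin\Lambda\), and a relation \(T\subseteq Z\times\R\) with
sections \(T_y=\{x:(y,x)\in T\}\), such that
\begin{enumerate}
\item[(a)] the characteristic function of \(T\) on \(Z\times\R\) is
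tame, and
\item[(b)] for each \(A\in\Lambda\) there is \(H\subseteq Z\) such
that \(H\), \(P\cap H\) and \(T\cap(H\times\R)\) are in \(\Lambda\),
and \(A\lew T_y\) for all \(y\in Z\setminus H\).
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Case 1. Every tame map into \(2\) with domain in \(\Lambda\) is
extendible.}
The fibres of any such map are then in \(\Lambda\). Put
\[
 D=(G\times\R)\cup(\R\times G),\qquad
 M(x_0,x_1)=\{i<2:x_i\in G\}.
\]
If \((\sigma_0,\sigma_1):\R\to D\) is continuous, the complements of
\(\sigma_0^{-1}[G]\) and \(\sigma_1^{-1}[G]\) are disjoint sets in
\(\cG\). Separating them gives a \(\Lambda\)-measurable \(r:\R\to2\)
with \(\sigma_{r(a)}(a)\in G\) for all \(a\). By
Lemmas~\ref{lem:steel}(2) and~\ref{lem:selection}, there is a tame
\(s:D\to2\) with
\begin{equation}\label{eq:selector}
 x_{s(x_0,x_1)}\in G\qquad((x_0,x_1)\in D).
\end{equation}
Let \(P=Z=G\) and \(T_y=\{x:s(x,y)=0\}\) for \(y\in G\). Then (a)
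holds, and \(T_y\subseteq G\) by \eqref{eq:selector}.

Given \(A\in\Lambda\), choose a continuous \(h\) with
\(A=h^{-1}[G]\). The set \(X=h[A]\) is in \(\Lambda\) and is contained
in \(G\). Put
\[
 H=\{y:(\exists x\in X)\ s(x,y)=1\}.
\]
The case hypothesis applies to the restriction of \(s\) to
\(X\times\R\), so \(H\in\Lambda\). By \eqref{eq:selector},
\(H\subseteq G\). Applying the hypothesis on \(\R\times H\) gives
\(T\cap(H\times\R)\in\Lambda\). If \(y\in G\setminus H\), then
\(X\subseteq T_y\subseteq G\), and hence \(A=h^{-1}[T_y]\). This
proves (b).

\smallskip
\noindent\emph{Case 2. Some tame \(v:C\to2\) with \(C\in\Lambda\) is
not extendible.}
Let \(Z=C\) and \(P=v^{-1}(1)\). Then \(P\notin\Lambda\), and
\(P\in\Gamma\) by Lemma~\ref{lem:steel}(3). Take \(\tau_0,\tau_1\) and
\(t\) from Proposition~\ref{prop:parallel} for this \(v\).

Code the finite sequences of pairs \((j,x)\in2\times\R\) by reals
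\(p\). This gives a continuous \(\pi:\R^2\to\R\) such that the maps
\(y\mapsto\pi(p,y)\) are exactly the finite compositions of maps
\(y\mapsto\tau_j(x,y)\), including the identity. All of them send
\(C\) into \(C\). For \(y\in C\) put
\[
 T_y=\{\langle p,x\rangle:t(x,\pi(p,y))=(0,1)\}.
\]
Property (a) follows from the tameness of \(t\).

Let \(A\in\Lambda\) have characteristic function \(\chi\). By
Lemma~\ref{lem:wadge} there is a continuous \(h:\R\to C\) with
\(v\circ h=\chi\). The map \((a,y)\mapsto t(h(a),y)\) is total and
tame, so it is \(\Lambda\)-measurable. For \(y\in C\) its value is
\((0,\chi(a))\) or \((1,v(y))\). Therefore the set
\[
 H_0=\{y\in C:(\exists a)\ t(h(a),y)\in\{(1,0),(1,1)\}\}
\]
is in \(\Lambda\), and so is
\[
 P\cap H_0=\{y\in C:(\exists a)\ t(h(a),y)=(1,1)\}.
\]
Put \(H=\{y\in C:(\forall p)\ \pi(p,y)\in H_0\}\). Then
\(H\in\Lambda\) and \(H\subseteq H_0\), so \(P\cap H\in\Lambda\).

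Let \(y\in H\). Each real \(\tau_j(x,\pi(p,y))\) has the form
\(\pi(p',y)\) and so belongs to \(H_0\). Hence
\[
 \langle p,x\rangle\in T_y\ \longleftrightarrow\
 \tau_0(x,\pi(p,y))\notin P\cap H_0\ \land\
 \tau_1(x,\pi(p,y))\in P\cap H_0 .
\]
This shows that \(T\cap(H\times\R)\in\Lambda\). Finally, let
\(y\in C\setminus H\) and choose \(p\) with
\(\pi(p,y)\in C\setminus H_0\). Then
\(t(h(a),\pi(p,y))=(0,\chi(a))\) for all \(a\). So
\(a\mapsto\langle p,h(a)\rangle\) reduces \(A\) to \(T_y\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Take \(P\), \(Z\) and \(T\) from Lemma~\ref{lem:family}. For
\(y\in Z\) and \(\alpha<\lambda\) put
\[
 \psi(y)=|T_y|,\qquad Z_\alpha=\{y\in Z:\psi(y)\leq\alpha\}.
\]
If \(f:\R\to Z\) is continuous, then \(\{(a,x):x\in T_{f(a)}\}\) is in
\(\Lambda\) by~(a), and its rank bounds the ranks of its sections.
Thus
\begin{equation}\label{eq:bounded}
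 f[\R]\subseteq Z_\alpha\quad\text{for some }\alpha<\lambda .
\end{equation}
Constant maps show that \(Z=\bigcup_{\alpha<\lambda}Z_\alpha\).

Fix \(\alpha<\lambda\). Choose \(A,B\in\Lambda\) with
\(|B|=\alpha<|A|\), and let \(H\) be given by~(b) for \(A\). Then
\(Z_\alpha\subseteq H\), and so
\[
 Z_\alpha=\{y\in H:T_y\lew B\ \lor\ \R\setminus T_y\lew B\}.
\]
This set is projective in \(H\), \(B\) and \(T\cap(H\times\R)\). The
same holds for the relation \(\psi(x)\leq\psi(y)\) on \(Z_\alpha\).
Hence both are in \(\Lambda\), and so is
\(P\cap Z_\alpha=(P\cap H)\cap Z_\alpha\). In particular \(P\) is a
wellordered union of sets in \(\Lambda\).

Let \(\varphi=\psi\restriction P\). The relation \(\leq^*_\varphi\) is
contained in \(Z\times\R\), and for \(x\in Z_\alpha\) and any \(y\),
\[
 x\leq^*_\varphi y\ \longleftrightarrow\
 x\in P\cap Z_\alpha\ \land\
 \neg\bigl(y\in P\cap Z_\alpha\land\psi(y)<\psi(x)\bigr).
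\]
The right side is in \(\Lambda\). By \eqref{eq:bounded}, the
characteristic function of \(\leq^*_\varphi\) on \(Z\times\R\) is
therefore tame, and Lemma~\ref{lem:steel}(3) puts \(\leq^*_\varphi\)
in \(\Gamma\). For \(<^*_\varphi\), replace \(\psi(y)<\psi(x)\) by
\(\psi(y)\leq\psi(x)\). Thus \(\varphi\) is a \(\Gamma\)-norm.

Since \(P\notin\cG\), every set in \(\Gamma\) is a continuous preimage
of \(P\) by (W3). Both the norm and the wellordered union pull back
to it.
\end{proof}

\section{Verification of the dichotomy}\label{sec:verification}

What remains is the usual analysis of projective-like hierarchies
\cite{kechris,kss}, which we arrange as an induction on Wadge rank.
Call a pointclass \emph{existential} if it is nonselfdual and closed
under \(\exists^\R\). Call it \emph{good} if it or its dual is normed.

\begin{proposition}\label{prop:successor}
For every good existential \(\Xi\) there is a good existential
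\(\Xi^+\supseteq\Xi\cup\cX\) which is contained in every existential
class containing \(\Xi\cup\cX\).
\end{proposition}

\begin{proof}
Suppose first that \(\Xi\) is not closed under \(\forall^\R\), and put
\(\Xi^+=\exists^\R\cX\). This class has a universal set, so it is
existential. It properly contains \(\cX\), so it contains \(\Xi\) by
(W3). Its minimality is clear.

If \(\cX\) is normed, then \(\Xi^+\) is normed by \eqref{eq:min}. If
\(\Xi\) is normed, then the dual \(\forall^\R\Xi\) of \(\Xi^+\) is
normed by the first periodicity theorem
\cite[Theorem~6B.1]{moschovakis}. No Boolean closure of \(\Xi\) is
needed here. Indeed, given a \(\Xi\)-norm \(\varphi\) on \(B\), the
norm \(\psi\) which that theorem puts on
\(\{x:(\forall u)\,B(x,u)\}\) satisfies
\begin{align*}
 x\leq^*_\psi y&\ \longleftrightarrow\
   (\forall\sigma)(\exists w)\ (x,\sigma(w))\leq^*_\varphi(y,w),\\
 x<^*_\psi y&\ \longleftrightarrow\
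   (\forall\tau)(\exists w)\ (x,\tau(w))<^*_\varphi(y,w),
\end{align*}
where \(\sigma\) and \(\tau\) range over strategies for I and II,
respectively.

Now suppose that \(\Xi\) is closed under both real quantifiers. Then
so is \(\cX\), and both are closed under finite unions and
intersections. Put \(\Xi^+=\{A\cup B:A\in\Xi,\ B\in\cX\}\). This class
has a universal set and is closed under \(\exists^\R\). It is minimal
because existential classes are closed under unions.

By symmetry we may assume that \(\Xi\) is normed. A set in the dual of
\(\Xi^+\) has the form \(A\cap B\) with \(A\in\Xi\) and \(B\in\cX\).
Let \(\varphi\) be a \(\Xi\)-norm on \(A\) and let \(\psi\) be its
restriction to \(A\cap B\). Then
\[
 x\leq^*_\psi y\ \longleftrightarrow\
 \bigl[x\leq^*_\varphi y\lor(x\in A\land y\notin B)\bigr]\land x\in B,
\]
and likewise for \(<^*\). The bracket is in \(\Xi\). So the dual of
\(\Xi^+\) is normed.
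\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ad}]
Part (2) is immediate from Theorem~\ref{thm:limit}. For (1), a normed
nonselfdual class has the reduction property by \eqref{eq:reduce}, so
its dual has the separation property. By (W4), at most one of
\(\Gamma\) and \(\cG\) is normed. It remains to show that every
existential class is good.

Suppose not, and let \(\Sigma\) be a counterexample whose complete
sets have least rank. Let \(\mathcal L\) be the family of existential
classes contained in \(\Sigma\cap\check\Sigma\), and put
\(\Lambda=\bigcup\mathcal L\). All members of \(\mathcal L\) are good.
A pointclass contained in \(\Sigma\) but not in \(\check\Sigma\)
equals \(\Sigma\) by (W3). Therefore
\begin{equation}\label{eq:good}
 \text{every good existential }\Xi\subseteq\Sigma
 \text{ belongs to }\mathcal L .
\end{equation}
In particular the class of open sets belongs to \(\mathcal L\), and
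\(\Xi\in\mathcal L\) implies \(\Xi^+\in\mathcal L\). By (W3), any
\(\Xi,\Xi'\in\mathcal L\) satisfy \(\Xi\subseteq\Xi'\) or
\(\Xi'\subseteq\cX\subseteq\Xi^+\). Hence \(\Lambda\) is a pointclass
closed under complements, finite unions and \(\exists^\R\).

We claim that \(\Lambda\) is closed under countable unions. Suppose
\(B_n\in\Lambda\) and \(\bigcup_nB_n\notin\Lambda\). Choose
\(\Xi_n\in\mathcal L\) containing \(B_n\), together with universal
sets \(G_n\in\Xi_n\). This needs only countable choice for reals,
since all these sets are continuous preimages of one complete set for
\(\Sigma\). Each \(\Xi\in\mathcal L\) is contained in some \(\Xi_n\).
Otherwise all \(B_n\) would belong to \(\Xi^+\), and so would their
union.

Let \(\Xi_\omega\subseteq\Sigma\) be the class of countable unions of
sets in \(\Lambda\). Each \(\Xi_n\) is closed under countable unions,
so \((\exists n)\,G_n((e)_n,x)\) is universal for \(\Xi_\omega\). The
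class is also closed under \(\exists^\R\), and so it is existential.
It is normed by the least index at which a point enters the union. By
\eqref{eq:good}, \(\Xi_\omega\subseteq\Lambda\). This contradiction
proves the claim.

Theorem~\ref{thm:limit} now gives a normed \(\Gamma\) such that
\(\Gamma\cap\cG=\Lambda\) and \(\cG\) is existential. Its complete
sets have the least rank \(\lambda\) outside \(\Lambda\). The complete
sets of \(\Sigma\) are also outside \(\Lambda\). If their rank
exceeded \(\lambda\), we would have \(\cG\in\mathcal L\), and so
\(\cG\subseteq\Lambda\), which is false. Their rank is therefore
\(\lambda\), and \(\Sigma\) is \(\Gamma\) or \(\cG\). Thus \(\Sigma\)
is good, contrary to its choice.
\end{proof}

\begin{remark}
Woodin showed from \(\AD+\DCR\) that the sets with \(\infty\)-Borel
codes form a pointclass closed under complements and \(\exists^\R\);
see \cite{ck,larson}. By Theorem~\ref{thm:ad}(2), every set of reals
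has such a code if and only if this pointclass is closed under
wellordered unions. Our argument does not establish that closure,
because it does not choose codes for the sets \(P\cap Z_\alpha\).
\end{remark}

\section*{Use of AI}

The proofs and the text of this paper were produced by the AI system
Claude (Anthropic). They have not yet been refereed.

\begin{thebibliography}{99}

\bibitem{addisonmosch}
J.~W. Addison and Y.~N. Moschovakis,
Some consequences of the axiom of definable determinateness,
\emph{Proc. Nat. Acad. Sci. U.S.A.} 59 (1968), 708--712.

\bibitem{ck}
A.~E. Caicedo and R.~Ketchersid,
A trichotomy theorem in natural models of \(\AD^+\),
in \emph{Set Theory and Its Applications}, Contemp. Math. 533,
Amer. Math. Soc., 2011, 227--258.

\bibitem{hms}
L.~Harrington, D.~Marker and S.~Shelah,
Borel orderings,
\emph{Trans. Amer. Math. Soc.} 310 (1988), 293--302.

\bibitem{reduction}
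S.~Hoffelner,
Forcing the \(\Pi^1_3\)-reduction property and a failure of
\(\Pi^1_3\)-uniformization, arXiv:2009.02209.

\bibitem{sepred}
S.~Hoffelner,
A failure of \(\Pi^1_{n+3}\)-reduction in the presence of
\(\Sigma^1_{n+3}\)-separation, arXiv:2312.02540.

\bibitem{piside}
S.~Hoffelner,
On a local variant of the 12th Delfino problem: the \(\Pi\)-side,
arXiv:2606.13210, version of 24 November 2026.

\bibitem{global}
S.~Hoffelner,
Global \(\Sigma\)-separation and fixed-level \(\Pi\)-uniformization in
forcing extensions of \(L\), arXiv:2611.37334.

\bibitem{jackson}
S.~Jackson,
Structural consequences of \(\AD\),
in \emph{Handbook of Set Theory}, Springer, 2010, 1753--1876.

\bibitem{jockusch}
C.~G. Jockusch, Jr.,
Semirecursive sets and positive reducibility,
\emph{Trans. Amer. Math. Soc.} 131 (1968), 420--436.

\bibitem{kechris}
A.~S. Kechris,
Classifying projective-like hierarchies,
\emph{Bull. Greek Math. Soc.} 18 (1977), 254--275.

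\bibitem{kss}
A.~S. Kechris, R.~M. Solovay and J.~R. Steel,
The axiom of determinacy and the prewellordering property,
in \emph{Cabal Seminar 77--79}, Lecture Notes in Math. 839,
Springer, 1981, 101--125.

\bibitem{larson}
P.~B. Larson,
\emph{Extensions of the Axiom of Determinacy},
University Lecture Series 78, Amer. Math. Soc., 2023.

\bibitem{martin}
D.~A. Martin,
The axiom of determinateness and reduction principles in the
analytical hierarchy,
\emph{Bull. Amer. Math. Soc.} 74 (1968), 687--689.

\bibitem{moschovakis}
Y.~N. Moschovakis,
\emph{Descriptive Set Theory}, second edition,
Math. Surveys Monogr. 155, Amer. Math. Soc., 2009.

\bibitem{steelclosure}
J.~R. Steel,
Closure properties of pointclasses,
in \emph{Cabal Seminar 77--79}, Lecture Notes in Math. 839,
Springer, 1981, 147--163.

\bibitem{steelsep}
J.~R. Steel,
Determinateness and the separation property,
\emph{J. Symbolic Logic} 46 (1981), 41--44.

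\bibitem{vanwesep}
R.~Van Wesep,
Separation principles and the axiom of determinateness,
\emph{J. Symbolic Logic} 43 (1978), 77--81.

\bibitem{vanwesepwadge}
R.~Van Wesep,
Wadge degrees and descriptive set theory,
in \emph{Cabal Seminar 76--77}, Lecture Notes in Math. 689,
Springer, 1978, 151--170.

\end{thebibliography}

\end{document}
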